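\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\setlist[enumerate]{label=\rm(\arabic*)}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\II}{\mathbb I}
\newcommand{\TT}{\mathbb T}\newcommand{\PP}{\mathbb P}\newcommand{\Af}{\mathbb A_f}
\newcommand{\FF}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}\newcommand{\cP}{\mathcal P}
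\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fh}{\mathfrak h}\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}\newcommand{\bA}{\mathbf A}
\newcommand{\bfm}{\mathbf m}\newcommand{\bz}{\mathbf z}\newcommand{\one}{\mathbf 1}
\newcommand{\sT}{\mathsf T}\newcommand{\rN}{\mathrm N}
\newcommand{\Lan}{\cL^{\mathrm{an}}}\newcommand{\Lalg}{\cL^{\mathrm{alg}}}
\newcommand{\LRS}{\cL^{\mathrm{RS}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Col}{Col}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\chari}{char}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\Gal}{Gal}

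\title[The main conjecture at $2$ and $3$]{Theta lifts to $U(3)$ and Kato's main conjecture for ordinary modular forms at the primes $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be $2$ or $3$, and let $f$ be a $p$-ordinary newform of any even weight on $\Gamma_0(N)$, with $p\nmid N$ and with absolutely irreducible residual representation. We prove the cyclotomic Iwasawa main conjecture for $f$ as an equality of ideals in the Iwasawa algebra, and we show that both $\mu$-invariants are zero. We assume no big image, no ramification at the primes dividing $N$, and no $p$-distinguishedness. The main new tool is a Hida family of theta lifts to a definite unitary group in three variables over $\QQ(\mu_{2p})$. We prove that this lift is injective modulo $p$, and we use its congruences with stable forms in place of Eisenstein congruences.
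\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a normalized newform $f\in S_k(\Gamma_0(N))$ of even weight $k\ge2$, with $p\nmid N$. Assume that $f$ is ordinary for a fixed embedding $\overline\QQ\hookrightarrow\overline\QQ_p$. Let $\cO$ be the valuation ring of a large finite extension of $\QQ_p$ and $\varpi$ a uniformizer. Write $\Gamma$ for the Galois group of the cyclotomic $\ZZ_p$-extension $\QQ_\infty/\QQ$ and $\Lambda=\cO[[\Gamma]]$. Let $\eta$ be a power of the Teichm\"uller character $\omega$, which has conductor $4$ when $p=2$.

The algebraic object is the dual ordinary Selmer group $X_{\ord}(f/\QQ_\infty)^\eta$ of $T\otimes\eta$, defined in Section~\ref{sec:selmer}. Here $T$ is a lattice in the Galois representation of $f$, normalized so that an arithmetic Frobenius at $\ell$ has trace $a_\ell(f)$.

The analytic object is the $p$-adic $L$-function
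\[
\cL_p(f/\QQ)^\eta=\frac1{\Omega_f^{\eta(-1)}}\int_{\ZZ_p^\times}\eta(a)[a]\,d\mu_f(a)\in\Lambda,\qquad
\mu_f(a+p^n\ZZ_p)=\frac{2\pi i}{\alpha^{n}}\int_\infty^{a/p^n}f_\alpha(z)\,dz .
\]
In this formula $f_\alpha$ is the $p$-stabilization with unit eigenvalue $\alpha$, and $[a]$ is the image of $a$ in $\Gamma$. The canonical periods $\Omega_f^\pm$ are chosen so that the numbers
\[
\frac{2\pi i}{\Omega^\pm_f}\Bigl(\int_x^yf(z)z^jdz\pm(-1)^j\int_{-x}^{-y}f(z)z^jdz\Bigr),\qquad x,y\in\PP^1(\QQ),\quad 0\le j\le k-2,
\]
generate $\cO$.

The main conjecture says that $\cL_p(f/\QQ)^\eta$ generates the characteristic ideal of $X_{\ord}(f/\QQ_\infty)^\eta$. Kato \cite{Kato} proved one divisibility after inverting $p$. For odd $p$, Skinner and Urban \cite{SU} proved the other under a ramification hypothesis. Burungale, Castella and Skinner \cite{BCS} removed that hypothesis for elliptic curves and $p\ge5$, and Yan and Zhu \cite{YZ} for elliptic curves and $p\ge3$. Xu \cite{Xu1} treated the central branch in every even weight for $p\geq5$. These results are integral only under a big image hypothesis. Following work of Fan and Wan on elliptic curves, Xu \cite[Theorem C]{Xu2} has since replaced big image by residual irreducibility over $\QQ(\mu_p)$, again for $p\ge5$. All of these equalities exclude $p=2$.

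We extend Xu's theorem to the two remaining primes, and obtain a stronger conclusion there.

\begin{maintheorem}[Kato's main conjecture at $2$ and $3$]\label{main:A}
Let $p\in\{2,3\}$. Let $f\in S_k(\Gamma_0(N))$ be a $p$-ordinary newform of even weight $k\ge2$, with $p\nmid N$, whose residual representation is absolutely irreducible. For $\eta\in\{1,\omega\}$:
\begin{enumerate}
\item The module $X_{\ord}(f/\QQ_\infty)^\eta$ is $\Lambda$-torsion.
\item We have $(\cL_p(f/\QQ)^\eta)=\chari_\Lambda X_{\ord}(f/\QQ_\infty)^\eta$ as ideals of $\Lambda$.
\item Both sides have $\mu$-invariant zero.
\end{enumerate}
\end{maintheorem}

In particular, Mazur's main conjecture and Greenberg's conjecture $\mu=0$ hold at $p=2$ for every elliptic curve $E/\QQ$ with good ordinary reduction at $2$ and $\Gal(\QQ(E[2])/\QQ)\simeq S_3$ (Corollary~\ref{cor:E}). When $p=2$, the theorem allows the residual representation to be dihedral, to be scalar on the decomposition group at $2$, and to be trivial on complex conjugation.

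The proof uses the field $K=\QQ(\mu_{2p})$, which is imaginary quadratic for exactly these two primes. Let $\II$ be a branch of a Hida family with the same residual representation as $f$. In Section~\ref{sec:branch} we attach to it two elements $\Lan,\Lalg\in\II[[\Gamma]]$, the two sides of the main conjecture over $K$. Call $\II$ a \emph{Steinberg branch} if inertia at some prime other than $p$ acts on its Galois representation through a nontrivial unipotent group. There are three steps.
\begin{enumerate}
\item On a Steinberg branch, Kato's Euler system shows that $\Lan/\Lalg$ is integral. It is then a unit as soon as its restriction to one curve in the two-variable space is a unit.
\item We restrict to the curve along which the twisted representation $\rho$ has determinant $\omega$, the quadratic character of $K$. There $\rho|_{G_K}\oplus1$ is the parameter of a theta lift to $U(3)$. Congruences between this lift and stable forms bound the Selmer group from below.
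\item Level raising produces points arbitrarily close to $f$ which lie on Steinberg branches. We pass to the limit.
\end{enumerate}
The first two steps give the following result.

\begin{maintheorem}[Theorems \ref{thm:inj} and \ref{thm:st}]\label{main:B}
Let $p\in\{2,3\}$.
\begin{enumerate}
\item The Hida family of theta lifts to $U(3)$ constructed in Section~\ref{sec:lift} is injective modulo the maximal ideal of the weight algebra.
\item On every Steinberg branch, $(\Lan)=(\Lalg)$ in $\II[[\Gamma]]$.
\end{enumerate}
\end{maintheorem}

We end with three remarks.

(1) Congruences with endoscopic lifts have been used to bound Selmer groups since Hida and Tilouine \cite{HT}; see \cite{AK} for Yoshida lifts. The usual obstacle is to show that the lift is nonzero modulo $p$. We do this by expanding modular functions at the supersingular point, in the spirit of Serre \cite{Serre}. Other borrowed ideas are credited where they are used.

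(2) The vanishing of the analytic $\mu$-invariant rests on the principle of Kim and Sun \cite{KS} that modular symbols with $p$-power denominators generate homology. See \cite{Cusp} for recent results on analytic $\mu$-invariants of elliptic curves. Our proof of the algebraic vanishing is close to the Bockstein argument of \cite{Xu2} for odd $p$, which Xu traces to manuscripts of Fan--Wan and of OpenAI.

(3) We prove nothing for residually reducible forms or for a general nebentypus. The nonvanishing argument uses that $K$ has class number one and that there is only one supersingular $j$-invariant, so it does not extend as it stands to $p\ge5$.

\section{Setup}

From now on $p\in\{2,3\}$, and $\bar\rho=T/\varpi T$ is absolutely irreducible. We enlarge $\cO$ when convenient; this does not affect Theorem~\ref{main:A}.

\subsection{Iwasawa algebras and Selmer conditions}\label{sec:selmer}
Let $\epsilon$ be the cyclotomic character. It identifies $\Gamma$ with $1+2p\ZZ_p=\ZZ_p^\times/\{\pm1\}$. Let $\mu_K=\cO_K^\times$, let $\rN$ be the norm of $K$, and fix $\pi\in\cO_K$ with $\rN\pi=p$. Fix a finite set $\Sigma\not\ni p$ of primes containing $5$, $11$ and the divisors of $N$, and put $S=\Sigma\cup\{p,\infty\}$. Let $M$ be an integer with prime factors $\Sigma$ such that $v_\ell(M)\ge v_\ell(N)+2$ for $\ell\in\Sigma$.

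Let $T'$ be an $\cO$-lattice with an action of $G_{\QQ,S}$ and a $G_{\QQ_p}$-stable filtration with quotient $\Fil^-T'$. Put $\bT=T'\otimes\Lambda^\iota$, where $\iota$ indicates the inverse of the tautological action, and $\bA=\Hom_{\rm cts}(\bT,\mu_{p^\infty})$. The Selmer group consists of the classes in $H^1(G_{\QQ,S},\bA)$ which vanish at $\Sigma$ and at $\infty$, and which at $p$ annihilate the kernel of $H^1(\QQ_p,\bT)\to H^1(\QQ_p,\Fil^-\bT)$. Its Pontryagin dual is $X(T')$. We set $X_{\ord}(f/\QQ_\infty)^\eta=X(T\otimes\eta)$, where $\Fil^-T$ is the unramified quotient.

Over $K$ we use Selmer complexes \cite{Nek}. For a $G_{K,S}$-module $D$ with a $G_{K_p}$-map $D\to D^-$, put
\[
C(D)=\mathrm{Cone}\bigl(R\Gamma(G_{K,S},D)\to R\Gamma(K_p,D^-)\bigr)[-1].
\]
A $1$-cocycle of $C(D)$ is a global cocycle $b$ together with an element $y\in D^-$ such that $b(g)$ maps to $(g-1)y$ for all $g\in G_{K_p}$.

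\subsection{Hida families and modular symbols}
Let $X_r$ be the modular curve for $\Gamma_0(M^2)\cap\Gamma_1(p^r)$. It has no elliptic points because $11\mid M$. Call a $q$-expansion \emph{depleted} if it is supported on exponents prime to $M$. The depleted forms are the image of the idempotent correspondence
\[
\mathsf e=\prod_{\ell\in\Sigma}\Bigl(1-\ell^{-1}\sum_{j\bmod\ell}\begin{pmatrix}1&j/\ell\\0&1\end{pmatrix}\Bigr).
\]
Let $\fm$ be the maximal ideal defined by $f_\alpha$ in the algebra of the $T_n$ with $(n,M)=1$, where $T_p=U_p$. Put
\[
\cH_r=\mathsf eH_1(X_r,\cO)_\fm,\qquad\cH=\varprojlim_r\cH_r,
\]
and let $\fh$ be the Hecke algebra of $\cH$. Since $\fm$ is not Eisenstein, paths $\{x,y\}$ between cusps define elements of $\cH$. Let $\jmath$ be the involution $\{x,y\}\mapsto\{-x,-y\}$.

We use Hida theory, which is available for all $p$ \cite{Hida,Wiles}, and write $e$ for the ordinary projector. The algebra $\fh$ is reduced and is dual to the corresponding module of ordinary families. Both $\fh$ and $\cH$ are finite free over the algebra $\Lambda_{\rm wt}=\cO[[\Gamma]]$ of diamond operators and satisfy the control theorem. Give $\cH$ the Galois action coming from the models of \cite{Kato}; complex conjugation acts as $\pm\jmath$. Then $\cH=T_\fh\otimes_\fh\cJ$, where $T_\fh$ is a free lift of $\bar\rho$ with $\tr\Frob_\ell=T_\ell$, and $\cJ$ has rank one at generic and at classical points. Generically $T_\fh$ has an unramified quotient at $p$ on which Frobenius acts by $U_p$.

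Define an $\cH$-valued measure $\bfm$ on $\ZZ_p^\times$ by
\[
\bfm(a+p^n\ZZ_p)=U_p^{-n}\{\infty,a/p^n\}.
\]
Let $m\in\cH[[\Gamma]]$ be its restriction to $1+2p\ZZ_p$, so that $\bfm=m+[-1]\jmath m$.

\begin{lemma}\label{lem:symbols}
Let $p\nmid N'$. Let $\phi$ be an $\FF$-valued modular symbol on $\Gamma_0(N'p)$ with non-Eisenstein Hecke eigenvalues and $U_p$-eigenvalue $\alpha\ne0$. If $\phi\{\infty,a/p^n\}=0$ whenever $n\ge1$ and $p\nmid a$, then $\phi=0$.
\end{lemma}
\begin{proof}
The matrices in $GL_2(\ZZ[1/p])^+$ which are upper triangular modulo $N'$ act transitively on the balls of $\PP^1(\QQ_p)$. The stabilizer of $\ZZ_p$ is $p^\ZZ\Gamma_0(N'p)$. So $\Phi\{x,y\}(g\ZZ_p)=\phi\{g^{-1}x,g^{-1}y\}$ is an equivariant symbol with values in functions on balls. These functions are harmonic, in the sense that the sum over the $p$ maximal sub-balls of a ball is $\alpha$ times the value on that ball.

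For $x\in\{0,\infty\}$, the harmonic functions supported on balls containing $x$ form a line. They are fixed by the unipotent matrices fixing $x$. By hypothesis $\Phi\{\infty,0\}$ vanishes on balls containing neither $0$ nor $\infty$. Hence $\Phi\{\infty,0\}=\delta_0-\delta_\infty$ with $\delta_x$ in these lines. The cocycle
\[
g\longmapsto\Phi\{\infty,g\infty\}+\delta_\infty-g\delta_\infty
\]
therefore vanishes on upper and on lower unipotent matrices. By Vaserstein's theorem \cite{Vas}, these generate the group of matrices in $SL_2(\ZZ[1/p])$ which are upper unipotent modulo $N'$. Evaluating at $\ZZ_p$, we get $\phi\{\infty,g\infty\}=0$ for $g\in\Gamma_1(N')\cap\Gamma_0(p)$. So $\phi$ is Eisenstein, and thus zero.
\end{proof}

\begin{corollary}\label{cor:mu}
The values of $\bfm$ generate $\cH$ over $\fh$. Moreover, $\mu(\cL_p(f/\QQ)^\eta)=0$.
\end{corollary}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:symbols} with $N'=M^2$ and Nakayama's lemma.

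For the second, reduce the normalized symbol of $f$ of sign $\eta(-1)$ modulo $\varpi$, and take its component $j=0$. This component is nonzero. Otherwise the symbol would kill every $(cz+d)^{k-2}$ by equivariance, so $T_p$ would kill the symbol, contrary to ordinarity. The component is $\Gamma_0(Np)$-invariant, since $d^{k-2}\equiv1\pmod p$. Passing to $f_\alpha$ leaves it unchanged if $k>2$, and leaves it nonzero by Ihara's lemma \cite{Ribet} if $k=2$. Since $\Gamma=\ZZ_p^\times/\{\pm1\}$, its values on the paths $\{\infty,a/p^n\}$ give the values of the measure $\cL_p(f/\QQ)^\eta$ modulo $\varpi$, up to units. Apply Lemma~\ref{lem:symbols}.
\end{proof}

\subsection{Branches and Beilinson--Kato elements}\label{sec:branch}
A \emph{branch} is an $\fh$-algebra $\II$ which is a normal domain, finite and torsion-free over $\Lambda_{\rm wt}$, together with a character $\kappa:\Gamma\to\II^\times$ such that $T_\II=T_\fh\otimes\II$ has determinant $\omega\kappa^2$. Every component of $\fh$ is covered by a branch.

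The image of $\cH\otimes\II$ in $\cH\otimes\Frac\II$ is isomorphic to $\fa T_\II$ for a nonzero ideal $\fa\subset\II$. By rescaling we can make $\fa$ prime to any given height-one prime. Let $\wedge$ be the determinant in a basis of $T_\II$. A \emph{point} of $\II$ is a continuous homomorphism $y$ to the valuation ring $\cO_y$ of a finite extension of $\QQ_p$. We denote by $T_y$ the lattice $(\fa T_\II\otimes\cO_y)/\text{torsion}$.

For a compact unramified $G_{\QQ_p}$-module $D$, the Coleman map is a functorial homomorphism
\[
\Col:H^1_{\rm Iw}(\QQ_p(\mu_{p^\infty}),D)\longrightarrow D[[\ZZ_p^\times]]
\]
interpolating dual exponentials \cite[\S\S16--17]{Kato}. Here $D$ is identified functorially with $(D\hat\otimes\hat\ZZ_p^{\rm ur})^{G_{\QQ_p}}$. We normalize its signs to agree with those in the interpolation formula for $\mu_f$.

The next statement is Kato's construction in a Hida family; compare \cite[\S3]{FK} for $p\ge5$. We include the deduction because the power of $2$ matters.

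\begin{theorem}[Kato]\label{thm:kato}
There are $h\in\cH$, an element $\Xi\in\fh[[\Gamma]]$ which is nonzero modulo $\fm$, and $\fh$-linear maps $\bz_n:\cH\to H^1_{\rm Iw}(\QQ(\mu_{np^\infty}),\cH)$, for $n$ prime to a fixed integer, such that:
\begin{enumerate}
\item For every $x$ the classes $\bz_n(x)$ form an Euler system. Up to a fixed sign, $\bz_n(\jmath x)$ is the complex conjugate of $\bz_n(x)$.
\item On every branch, $h$ lies in $\Fil^+T_\II$ and $\Col(\bz_1(x)\wedge h)=\Xi\cdot(x\wedge\bfm)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:mu}, $\cH$ is generated by paths $x=\{\infty,a/A\}$ with $A$ a fixed power of $p$. Fix $c,d>1$ congruent to $1$ modulo $6AM^2$. To $x$ attach Kato's integral classes
\[
{}_{c,d}z_{1,M^2p^r,np^s}(2,1,1,a(A),\mathrm{prime}(Mnp)),
\]
projected to $\cH_r$. They satisfy the Euler system relations \cite[\S8]{Kato}.

Consider a weight two eigenform $g$ occurring in $\cH_r$ and a character $\chi$ modulo $np^s$. By \cite[Theorems 5.6 and 9.7]{Kato}, which allow $p=2$, the differential $\sum_\sigma\chi(\sigma)\exp^*(\sigma z)$ on the $g$-component has period class with $\pm$-part
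\begin{equation}\label{eq:erl}
\Xi(g,\chi^{-1})\,L^{(Mnp)}(g,\chi,1)\,x^\pm .
\end{equation}
The sign is determined by $\chi(-1)$. The element $\Xi$ is the product of Kato's two smoothing factors, and modulo $\fm$ it is a unit times $(1-[c])(1-[d])$.

The Iwasawa cohomology of $\cH_r$ has no $p$-torsion, since $\bar\rho$ is absolutely irreducible. Its elements are determined by these dual exponentials, by \cite[Theorem 12.4]{Kato} for the twists of $g$ and Rohrlich's nonvanishing theorem \cite[Theorem 13.5]{Kato}. As \eqref{eq:erl} is Hecke-linear in $x$, the classes define linear maps on $\cH_r$. These maps are compatible in $r$ and satisfy (1).

Let $W_r$ be the Atkin--Lehner involution at $p$. The Hodge--Tate map sends $\cH_r$, through its unramified quotient, to differentials on $X_r$ over $\mathbb C_p$. Its values are limits of pullbacks of $dt/t$ under homomorphisms to $\mu_{p^s}$, so they are N\'eron differentials over a field of semistable reduction. They therefore have integral $q$-expansion at the cusp $W_r\infty$. By Poincar\'e duality, the first coefficient of this expansion is given by $x\mapsto(x\cdot W_rh_r)$ for some $h_r\in\cH_r$, and this functional factors through the unramified quotient.

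Now pair \eqref{eq:erl}, for $n=1$, with the cycle $W_r\int\chi^{-1}d\bfm$. Birch's formula evaluates the integral of $g$ over $\int\chi^{-1}d\bfm$ as $L^{(Mp)}(g,\chi,1)$ times the interpolation factor of $\Col$. Cancelling the $L$-value, which is nonzero for almost all $\chi$, we obtain
\[
\Col(\bz_1(x)\cdot W_rh_r)=\Xi\,(x\cdot W_r\bfm).
\]
On each eigencomponent the pairing $(x\cdot W_rx')$ is a nonzero multiple of $x\wedge x'$. The identity determines $h_r$, so the $h_r$ are compatible. Part (2) follows because weight two points are dense.
\end{proof}

The Iwasawa cohomology of $\fa T_\II$ and of $T_y$ is torsion-free over $\II$ and $\cO_y$ respectively, so the maps $\bz_n$ descend to these modules. Equip $T_\II$ with the map $x\mapsto x\wedge h$ to the unramified module $\II$. Then $C(T_\II\hat\otimes\Lambda^\iota)$ is a perfect complex of Euler characteristic zero. Define
\[
\Lan=m\wedge\jmath m,\qquad(\Lalg)={\det}^{-1}C(T_\II\hat\otimes\Lambda^\iota),\qquad\delta=\Lan/\Lalg .
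\]
Proposition~\ref{prop:mu} will show that the complex is generically acyclic. Rescaling $\fa$ by $u$ multiplies both $\Lan$ and $\Lalg$ by $u^2$, so it does not change $\delta$. We define $\Lan_y$, $\Lalg_y$ and $\delta_y$ in the same way from a basis of $T_y$. If $y(\fa)\ne0$, then $\delta_y=y(\Lan)/y(\Lalg)$ up to a unit.

\section{Theta lifts to $U(3)$}

\subsection{The Hermitian space and the tame level}
Let $B$ be the quaternion algebra ramified at $p$ and $\infty$, with maximal order $\cO_B\supset\cO_K$. Give the left $K$-vector space $V=K\oplus B$ the Hermitian form with $Q(x,b)=((x,b),(x,b))=\rN x+\rN b$. The lattice $\cO_K\oplus\cO_B$ is self-dual away from $p$. Put $G=U(V)$ and $e_0=(1,0)$. The stabilizer of $e_0$ is $U(B)$, and $SU(B)$ is the norm one group $B^1$ acting on the right.

For $\ell\in\Sigma$ write $\cO_\ell=\cO_K\otimes\ZZ_\ell$. Choose a hyperbolic basis $e_+,e_-$ of $\cO_B\otimes\ZZ_\ell$ and write $v=b_+e_++xe_0+b_-e_-$. Let $\psi$ be an additive character of $\QQ_\ell$ with kernel $\ZZ_\ell$. Define
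\begin{gather*}
\phi_\ell(v)=\psi(\tr b_+)\,\one\bigl[b_+\in M^{-1}\cO_\ell,\ x\in1+M\cO_\ell,\ b_-\in M^2\cO_\ell\bigr],\\
J_\ell=\left\{g\in G(\QQ_\ell):g-1\in\begin{pmatrix}M\cO_\ell&M^{-1}\cO_\ell&M^{-2}\cO_\ell\\M^2\cO_\ell&M\cO_\ell&M^{-1}\cO_\ell\\M^3\cO_\ell&M^2\cO_\ell&M\cO_\ell\end{pmatrix}\right\}.
\end{gather*}
Then $J_\ell$ is a pro-$\ell$ group, $\psi_J(g)=\psi(\tr g_{12})$ is a character of it, and $\phi_\ell(gv)=\psi_J(g)\phi_\ell(v)$. For $\ell\notin S$ let $\phi_\ell$ be the characteristic function of the lattice and $J_\ell$ its stabilizer. Put $\phi=\prod_{\ell\ne p}\phi_\ell$ and $J=\prod_{\ell\ne p}J_\ell$. As $|\Sigma|\ge2$, no conjugate of $J$ contains a nontrivial torsion element of $G(\QQ)$.

Part (2) of the next lemma is Rodier's argument \cite{Rodier}, for subgroups of the shape used by Raskin \cite{Raskin}.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The group $J$ is transitive on the vectors of norm one in the support of $\phi$.
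\item Let $\ell\in\Sigma$. In a smooth complex representation of $G(\QQ_\ell)$, the $\psi_J$-eigenspace injects into the Whittaker coinvariants. For an irreducible representation it therefore has dimension at most one, and it vanishes unless the representation is generic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is standard for $\ell\notin S$. For $\ell\in\Sigma$, an upper unipotent element of $J_\ell$ makes $b_+=0$, by Hensel's lemma. A lower unipotent element then makes $b_-=0$, and a diagonal one makes $x=1$.

(2) Let $\varepsilon_M$ be the idempotent of $(J_\ell,\psi_J)$, and let $\cN_M$ be the upper unipotent part of $J_\ell$. Replace $M$ by $M\ell$ to define $\varepsilon_{M\ell}$ and $\cN_{M\ell}$. On the image of $\varepsilon_M$, the operator $\varepsilon_{M\ell}$ is the twisted average over $\cN_{M\ell}$. We claim that $\varepsilon_Mu\varepsilon_M=0$ for $u\in\cN_{M\ell}\setminus\cN_M$. Then $\varepsilon_M\varepsilon_{M\ell}\varepsilon_M$ is a nonzero multiple of $\varepsilon_M$, and iteration proves (2).

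It suffices to find $g\in\ker\psi_J$ with $u^{-1}gu\in J_\ell\setminus\ker\psi_J$. If $u_{12}\notin M^{-1}\cO_\ell$, take $g=\diag(a,1,\bar a^{-1})$ with $a\in1+M\cO_\ell$. The conjugate lies in $J_\ell$ and has $(1,2)$-entry $(a-1)u_{12}$. Otherwise we may change $u$ by $\cN_M$ so that $u_{12}=0$ and $u_{13}\notin M^{-2}\cO_\ell$. Take $g$ lower unipotent with $g_{32}\in M^2\cO_\ell$ and $g_{31}\in M^4\cO_\ell$. The conjugate lies in $J_\ell$ because $\ell^2\mid M$, and has $(1,2)$-entry $-u_{13}g_{32}$. In each case a suitable choice makes $\psi_J\ne1$.
\end{proof}

\subsection{Ordinary forms and their Galois representations}\label{sec:ordinary}
Let $\Lambda_0$ be another copy of $\cO[[\Gamma]]$, and put $\chi(a)=[\rN a]$ for $a\in\cO_{K_p}^\times$. Let $\cX$ be the cone of nonzero isotropic vectors in $V_p$. A \emph{test function} is a continuous, compactly supported, $\Lambda_0$-valued function with $\Phi(av)=\chi(a)\Phi(v)$ for all $a\in\cO_{K_p}^\times$. A \emph{distribution} is a $\Lambda_0$-linear form on test functions.

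Choose $f_\pm\in\cX$ with $(f_+,f_-)=1$, and $w\in G(\QQ_p)$ exchanging them. They determine a diagonal torus and opposite unipotent groups $\cN^\pm$ fixing $f_\pm$. Let $I_p=\cN_0^-T_0\cN_0^+$ be the product of the maximal compact subgroup $T_0$ of the torus with a deep principal congruence subgroup normalized by $w$. Put $\cX_\pm=I_pf_\pm$. Then $(\cX_+,\cX_-)\subset\cO_{K_p}^\times$.

Consider functions $\varphi$ from $G(\QQ)\backslash G(\Af)$ to distributions on $\cX_+$ which are equivariant under $I_p$ and transform under $J$ by $\psi_J^{-1}$. The set $\pi^{-1}\cX_+$ is a finite disjoint union of translates of $\cX_+$, and this decomposition defines the usual operator $U$. Let $\cA$ be the $U$-ordinary part. Define $\cA'$ in the same way with $\psi^{-1}$ in place of $\psi$.

Modulo any open ideal, $U$ is topologically nilpotent on the kernel of integration against $u\mapsto\chi((u,f_-))$. Also $G(\QQ)$ acts freely on $G(\Af)/JI_p$. So Hida's control argument applies. The module $\cA$ is finite free over $\Lambda_0$, and its fibre at a finite order character $\nu$ of $\Gamma$ is a space of classical ordinary forms with trivial archimedean component. Its fibre at the maximal ideal is the ordinary part of the space of $I_p$-invariant functions with values in the residue field.

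Define
\begin{equation}\label{eq:pairing}
\langle\varphi,\varphi'\rangle=\sum_{g\in G(\QQ)\backslash G(\Af)/JI_p}\ \iint_{\cX_+\times\cX_+}\chi((u,wu'))\,d\varphi(g)(u)\,d\varphi'(gw)(u').
\end{equation}
Modulo the maximal ideal this is the perfect pairing $\sum_gF(g)F'(gw)$, for which $U$ is self-adjoint. Hence \eqref{eq:pairing} is a perfect pairing $\cA\times\cA'\to\Lambda_0$.

A $G(\QQ)$-equivariant family $(\varphi_g)_{g\in G(\Af^p)}$ of distributions on all of $\cX$, transforming correctly under $J$, defines an element of $\cA$ by restriction. Indeed, its restrictions $\varphi_j$ to the translates of $\pi^j\cX_+$ satisfy $\varphi_j=U\varphi_{j+1}$. For the same reason, the family vanishes modulo the maximal ideal if that element does.

For a split prime $\ell=\lambda\bar\lambda\notin S$, write the lattice at $\ell$ as $L_1\oplus L_1^*$, with $L_1$ its $\lambda$-component. Let $T_\lambda$ be the sum over the lattices $L_1'\oplus L_1'^*$ with $L_1'$ of index $\ell$ in $L_1$. Its adjoint is $T_{\bar\lambda}$. Let $\TT\subset\End\cA$ be generated by the $T_\lambda$, the centre and $U$. It acts on $\cA'$ by transposition.

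We use the following facts about an automorphic representation $\Pi$ occurring at a character $\nu$ with $\nu^4\ne1$.
\begin{enumerate}[label=\rm(U\arabic*)]
\item $\Pi_p$ is an irreducible principal series with a single ordinary line. Its base change is $\mu\boxplus1\boxplus\mu^{-1}$, where $\mu=\nu\circ\rN$ on units.
\item $\Pi$ has multiplicity one. It has an isobaric base change to $GL_3/K$ with conjugate self-dual summands, and this base change determines its local packets \cite[Chapters 13--14]{Rog}. Each local packet has at most one generic member \cite{FGJR}.
\item There is a semisimple three-dimensional representation $r$ of $G_{K,S}$ with $r^c\simeq r^\vee$ and $\tr r(\Frob_\lambda)=\ell^{-1}T_\lambda$. It is irreducible if the base change is cuspidal \cite{BR}.
\item $r|_{G_{K_p}}$ is upper triangular with diagonal characters $\Psi^{-1},1,\Psi$. Here $\Psi^c=\Psi$, and $\Psi$ has the Hodge--Tate weights of $\epsilon^{-1}$. It is given in terms of $\nu$ and the eigenvalue of $U$ by a formula independent of $\Pi$. This follows from local-global compatibility \cite{Car} and weak admissibility, as in \cite{Ger}.
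\end{enumerate}
By (U1), $\TT$ is reduced. By density, each component of $\TT$ carries a semisimple representation $r$ as in (U3). The characteristic polynomials of $r$, and the character $\Psi$, take values in $\TT$. On a component where $r$ is absolutely irreducible, $\Psi$ is a quotient of $r|_{G_{K_p}}$, because this is a closed condition.

\subsection{The lift}\label{sec:lift}
Put $Z=\{a\in(\cO_K/M)^\times:\rN a=1\}/\mu_K$. Consider ordinary $\Lambda_0$-adic cusp forms of tame level $\Gamma_0(M^2)\cap\Gamma_1(M)$ whose specialization at $\nu$ has weight three and character $\omega\nu^2$ at $p$. Let $\bS_0$ be the module of depleted ones of tame level $\Gamma_0(M^2)$. Let $\bS$ be the module of tuples $(F_a)$ of such forms, indexed by $a\in(\cO_K/M)^\times/\mu_K$, such that:
\begin{itemize}
\item $F_a$ is supported on exponents congruent to $\rN a$ modulo $M$;
\item $F_a|\langle d\rangle=F_{a/d}$ for the diamond operators modulo $M$;
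\item $F_{za}=F_a$ for $z\in Z$ of order prime to $p$.
\end{itemize}
Both modules are finite free and satisfy the control theorem and the $q$-expansion principle. Put $\bS^*=\Hom(\bS,\Lambda_0)$, and define $\Nm:\bS\to\bS_0$ by $\Nm F=\sum_aF_a$.

Extend a test function $\Phi$ on $\cX$ to one on $\{v\ne0:Q(v)\in\ZZ_p\}$. For $g\in G(\Af^p)$ put
\[
\Theta_a(\Phi,g)=\sum_{v\in V}\Phi(v)\,\phi(a^{-1}g^{-1}v)\,q^{Q(v)},
\]
where $a$ acts at the primes in $\Sigma$. This is a $p$-adic limit of theta series of weight three. It is cuspidal as a $p$-adic form because $\Phi$ vanishes near $0$. It has the stated tame level because $Q\in M^{-2}\ZZ_\ell$ on the support of the Fourier transform of $\phi_\ell$. Applying $e$ and averaging over the prime-to-$p$ part of $Z$, we obtain an element $e\Theta(\Phi,g)$ of $\bS$. It depends only on $\Phi|_\cX$, since $e$ sees only exponents that tend to zero $p$-adically. The \emph{theta lift} is
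\[
\vartheta:\bS^*\to\cA,\qquad\vartheta(\beta)_g(\Phi)=\beta(e\Theta(\Phi,g)).
\]
We define $\vartheta':\bS^*\to\cA'$ in the same way from $\psi^{-1}$. Every result about $\vartheta$ also holds for $\vartheta'$.

Counting the lattices that contain a given vector shows that $T_\lambda$ sends the characteristic function of the lattice $L$ to $\ell\one_L+\one_{\bar\lambda^{-1}L}\one[Q\in\ZZ_\ell]+\ell^2\one_{\lambda L}$. Hence
\begin{equation}\label{eq:hecke}
T_\lambda\Theta_a=\ell\,\Theta_a+[\ell]^{-1}\,\Theta_{\bar\lambda a}|T_\ell .
\end{equation}
Replacing $\Phi(v)$ by $\Phi(\pi v)$ replaces $\Theta_a$ by $\Theta_{\pi a}|U_p$.

\begin{theorem}\label{thm:inj}
The map $\vartheta$ is injective modulo the maximal ideal of $\Lambda_0$, so it is split injective. The map $\Nm$ is surjective.
\end{theorem}

\subsection{Nonvanishing modulo $p$}
Let $\cV$ be the space of regular functions on the ordinary locus of $X_0(M^2)$ over $\FF$ which vanish at the cusps and are depleted. Our weight character is trivial modulo the maximal ideal, so $\bS_0$ reduces into $e\cV$.

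In characteristic $p$ we have $\Delta=1/j$ and $q\,d\Delta/dq=\Delta$. The ring of functions on the ordinary locus of level one is $\FF[\Delta]$. The kernel of $U_p$ on it is the span $\cP$ of the $\Delta^i$ with $p\nmid i$. Write $g_M(q)=g(q^{M^2})$.

Put $\cU=\cO_{K_p}^\times/\ZZ_p^\times\mu_K\simeq\ZZ_p$. For a compact open set $\cY\subset\cU$ let $\theta_\cY=\sum q^{\rN x}\in\cV$. The sum is over $x\in\cO_K/\mu_K$ prime to $Mp$ with $x^{-1}\in\cY$.

\begin{lemma}\label{lem:ideal}
Let $\beta\ne0$ be a linear form on $\cV$ with $\beta\circ U_p=\alpha\beta$ and $\alpha\neq0$. Then $\beta(\theta_\cY g_M)\ne0$ for some $\cY$ and some $g\in\cP$.
\end{lemma}
\begin{proof}
Take $\cY$ nonempty and disjoint from $\cY^{-1}$, and put $\theta=\theta_\cY$. By Dirichlet's theorem for $K$, every class in $(\ZZ/M^2)^\times$ contains a prime at which $\theta$ has coefficient $1$.

\underline{Step 1.} We show that the powers $\theta^{p^i}$ span a submodule of full rank in $\cV$ over $\FF[\Delta_M]$. The conjugates of a function over $\FF(\Delta_M)$ are indexed by $\PP^1(\ZZ/M^2)$ and permuted by $SL_2(\ZZ/M^2)$. The rank of $\cV$ is the dimension of the representation $\mathsf u$ of functions on $\PP^1(\ZZ/M^2)$ which, for each $\ell\in\Sigma$, have sum zero on the fibres of reduction modulo $M^2/\ell$.

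Forming linear combinations of conjugates of $\theta$ gives an equivariant map on $\mathsf u$. The affine points correspond to the functions $\theta(z+i/M^2)$. By our choice of $\theta$, the map is injective on functions supported on affine points. Let $M_0=\prod_{\ell\in\Sigma}\ell$. The kernel of reduction modulo $M^2/M_0$ has order prime to $p$, and it acts through disjoint sets of characters on the parts of $\mathsf u$ lying over different points of $\PP^1(\ZZ/M_0)$. So every nonzero subrepresentation of $\mathsf u$ contains a nonzero function supported over one such point, which we may move to an affine point. The map is therefore injective.

The conjugates of $\theta$ thus span a space of dimension at least $\dim\mathsf u$. They cannot all be roots of a nonzero additive polynomial of degree less than $p^{\dim\mathsf u}$. This proves the claim.

\underline{Step 2.} Suppose $\beta(\theta g_M)=0$ for all $g\in\cP$. Each product $\theta^{p^i}\Delta_M^j$ arises by a substitution $q\mapsto q^{p^s}$ either from some $\theta g_M$ or from a series killed by $U_p$. So $\beta$ kills all these products. By Step 1, the ideal $\{F\in\FF[\Delta_M]:\beta(F\cV)=0\}$ is nonzero. It is stable under $U_p$, because $U_p(F)\,v=U_p(F\cdot v(q^p))$.

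If $F$ is monic of degree $d<p^s$, then $U_p^s(\Delta_M^{p^s-d}F)=\Delta_M$. Hence the ideal contains $\Delta_M$. Any $v\in\cV$ vanishes at the cusps, so $v(q^{p^s})\in\Delta_M\cV$ for large $s$. Then $\beta(v)=\alpha^s\beta(v(q^{p^s}))=0$, a contradiction.
\end{proof}

Let $\FF[[u]]$ be the deformation ring in characteristic $p$ of the unique supersingular elliptic curve, whose endomorphism ring is $\cO_B$. The group $\cO_{B,p}^\times$ acts continuously on $\FF((u))$, with $\ZZ_p^\times$ acting trivially, and $\cP$ embeds in the $\cO_B^\times$-invariants. By Serre--Tate theory, an element of $\cO_B$ of norm $n$ prime to $p$ carries a deformation to its quotient by a subgroup of order $n$. Every such subgroup arises in this way. Thus the weight zero Hecke operator $\sT_n=nT_n$ is
\begin{equation}\label{eq:ss}
\sT_ng=\sum_{b\in\cO_B/\cO_B^\times,\ \rN b=n}b\cdot g .
\end{equation}
Let $\TT_1$ be the completed algebra of the $\sT_n$ on $\cP$. It is dual to $\cP$ under $(t,g)\mapsto a_1(tg)$. It is a power series ring in two variables, by \cite{NS} for $p=2$ and by \cite[Appendix]{BK} for $p=3$. Write $\TT_1[[\cU]]=\TT_1[[Y]]$. For $t=\sum Y^it_i$ and $g\in\cP$, put $t\cdot g=\sum Y^i(t_ig)\in\FF((u))$.

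\begin{lemma}\label{lem:faithful}
We have $\sT_\ell\ne0$ for every prime $\ell\ne p$. If $t\in\TT_1[[\cU]]$ is nonzero, then $t\cdot g\ne0$ for some $g\in\cP$.
\end{lemma}
\begin{proof}
If $\sT_\ell$ killed $\cP$, it would kill every $\Delta^i$ with $i\ge1$, as it commutes with $p$-th powers. But $\sT_\ell\Delta^i$ is the $i$-th power sum of $\ell+1$ distinct nonzero functions, and these sums cannot all vanish.

Choose $g$ with some $t_ig\ne0$. The $\TT_1$-module generated by the sequence $(t_ig)_i$ is finite-dimensional, so it contains an eigenvector. After changing $g$, all the $t_ig$ are therefore multiples of one eigenform $g_0$, and $t\cdot g=F(Y)g_0$ with $F\ne0$. If this vanished, an open subgroup of $\cO_{K_p}^\times$ would fix $g_0$. Since $\FF((u))$ is finite over $\FF((1/g_0))$, that subgroup would act through a finite quotient. Some power of a split prime $\lambda$ would then act trivially. This would give the generic elliptic curve an endomorphism outside $\ZZ$, which is impossible.
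\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inj}]
\underline{Step 1: reduction to the norm.} Let $W\subset\bar\bS=\bS\otimes\FF$ be the span of the $e\Theta(\Phi,g)$. It is stable under $Z$, which acts through the centre of $G$. We must show that $W=\bar\bS$. We claim that it is enough to prove $\Nm W=e\cV$.

Indeed, $\Nm$ is the norm map of the group $Z$ followed by the injection $\bar\bS^Z\to e\cV$, $F\mapsto\sum_{a\bmod Z}F_a$. So $\Nm W=e\cV$ implies that every invariant is a norm from $W$. Since $Z$ acts through a $p$-group, $\bar\bS$ is then free over its group algebra, and the norm identifies coinvariants with invariants. Nakayama's lemma gives $W=\bar\bS$, and also the surjectivity of $\Nm$.

Suppose then that $\Nm W\ne e\cV$. As $\Nm W$ is $U_p$-stable, there is a form $\beta$ as in Lemma~\ref{lem:ideal} which kills $\sum_a\Theta_a(\Phi,g)$ for all $\Phi$ and $g$. Define $t_\beta\in\TT_1[[\cU]]$, viewed as a measure, by
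\[
a_1(t_\beta(\cY)g)=\beta\bigl(\theta_\cY\cdot(q\,dg/dq)_M\bigr)\qquad(g\in\cP).
\]
Lemma~\ref{lem:ideal} says that $t_\beta\ne0$.

\underline{Step 2: the primes in $\Sigma$.} We may replace $\phi_\ell$ by any linear combination of its translates under $U(B_\ell)$. Sum the translates by $\diag(a,1,\bar a^{-1})$ for $a\in(\cO_\ell/M)^\times$, translate by $\diag(M,1,M^{-1})$, and write $b=Mb'$. Ideals of $\cO_K$ prime to $p$ have norm $1$ modulo $p$. So the factor of $\phi_\ell$ on $B_\ell$ becomes, modulo $p$,
\[
\phi^\flat(b')=\sum_{\mathfrak d\mid\ell}\mu(\mathfrak d)\,\one[b'_+\in\mathfrak d^{-1},\ b'_-\in\cO_\ell].
\]
Put $L=\cO_B\otimes\ZZ_\ell$.

If $\ell$ is inert, then $\phi^\flat=\one_L-\one_{L'}$, where $L'$ is adjacent to $L$ in the tree of $U(B_\ell)$. Differences of translates give $\one_{L''}-\one_L$ for each of the $\ell(\ell+1)$ lattices $L''$ at distance two from $L$. As $p\mid\ell+1$, their sum is $\sum_h\one_{\ell^{-1}Lh}$, over primitive $h\in\cO_B^\times\backslash\cO_B$ of norm $\ell^2$. We use this function and put $t_\ell=\sT_\ell^2$.

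If $\ell=\lambda\bar\lambda$ splits, write $L=L_1\oplus L_1^*$. For each $L_1'\subset L_1$ of index $\ell$, the function $(\one_{L_1'}-\one_{L_1})\otimes(\one_{L_1'^*}-\one_{\ell^{-1}L_1^*})$ is a translate of $\phi^\flat$. We have
\[
\textstyle\sum\one_{L_1'}=\one_{L_1}+\ell\one_{\ell L_1},\qquad\sum\one_{L_1'^*}=\one_{\ell^{-1}L_1^*}+\ell\one_{L_1^*}.
\]
As $p\mid\ell-1$, the sum of these translates is $\sum_h\one_{\bar\lambda^{-1}Lh}-\one_{\lambda\bar\lambda^{-1}L}-\one_L$, over $h\in\cO_B^\times\backslash\cO_B$ of norm $\ell$. We use this function and put $t_\ell=[\bar\lambda]^{-1}(\sT_\ell-[\lambda]-[\bar\lambda])$.

In both cases $t_\ell\ne0$. Put $t_\Sigma=\prod_{\ell\in\Sigma}t_\ell$.

\underline{Step 3: the prime $p$.} Let $g\in\cP$, and let $\mathsf w$ be a continuous linear form on $\FF((u))$. Let $\mathcal F$ be a compact open fundamental domain for $\cO_{B,p}^\times/\cO_B^\times$. Modulo the maximal ideal, take the test function
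\[
\Phi(x,b)=\one[x\in\cO_{K_p}^\times]\ \one_{\mathcal F}(x^{-1}b)\ \mathsf w(x^{-1}b\cdot g).
\]
By \eqref{eq:ss}, the series $\sum_a\Theta_a$ formed with these local choices is
\[
\sum_{x}q^{\rN x}\sum_{p\nmid n}\mathsf w(x^{-1}t_\Sigma\sT_n\cdot g)\,q^{M^2n},
\]
where $x\in\cO_K/\mu_K$ is prime to $Mp$. Any linear form $\mathsf w'$ on $\TT_1g$ equals $a_1\circ t'$ for some $t'\in\TT_1$, and then $\sum_n\mathsf w'(\sT_ng)q^n=q\,d(t'g)/dq$. It follows that
\[
\beta\Bigl(\theta_\cY\sum_n\mathsf w'(\sT_ng)q^{M^2n}\Bigr)=\mathsf w'(t_\beta(\cY)g).
\]
Summing over small sets $\cY$, we find that $\beta$ takes the value $\mathsf w(t_\beta t_\Sigma\cdot g)$ on our series. Since $\TT_1[[\cU]]$ is a domain, $t_\beta t_\Sigma\ne0$. By Lemma~\ref{lem:faithful} this value is nonzero for some $g$ and $\mathsf w$. This contradicts the choice of $\beta$.
\end{proof}

\subsection{Endoscopic forms}
Let $\cA^1\subset\cA$ be the saturated submodule belonging to the components of $\TT$ on which $r=\tau\oplus1$ with $\tau$ residually equal to $\bar\rho|_{G_K}$. Define $\cA'^1\subset\cA'$ in the same way.

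\begin{proposition}\label{prop:endo}
We have $\cA^1\subset\vartheta(\bS^*)$ and $\cA'^1\subset\vartheta'(\bS^*)$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:inj} the cokernel of $\vartheta$ is free. So it suffices to check the inclusion over $\overline\QQ_p$ at each $\nu$ with $\nu^4\ne1$. Let $\Pi$ occur there with $r=\tau\oplus1$. By (U3) its base change is not cuspidal. By (U1) and (U2) it is then $\sigma\boxplus1$ with $\sigma$ cuspidal on $GL_2/K$. By (U1), (U2) and Lemma~\ref{lem:local}, the forms with Galois representation $r$ span a line. We produce a theta lift in this line.

The character $\det\tau$ is the base change of the central character of $\Pi$, which is a character of $Z$ of $p$-power order. So $\det\tau=\xi/\xi^c$ for a ray class character $\xi$ modulo $M$ of $p$-power order. Then $\tau\xi^{-1}$ is invariant under conjugation, and it descends to a twist of the representation of a newform of weight three. The determinant of the descent is odd, hence equal to $\omega\,\xi|_\QQ^{-1}$. By (U4), one of the two descents has an ordinary twist. We thus obtain an ordinary eigenform $g$ of weight three and character $\omega\nu^2\xi|_\QQ^{-1}$ with
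\[
\tr\tau(\Frob_\lambda)=\ell^{-1}\nu(\ell)^{-1}\xi(\lambda)\,a_\ell(g).
\]
Its Swan conductors away from $p$ are those of $\bar\rho$, so its tame level divides $M$.

The series $F_a=\xi(\bar a)\sum_{n\equiv\rN a\,(M)}a_n(g)q^n$ define an element of the fibre of $\bS$ at $\nu$. Let $\beta$ send an element $F'$ of that fibre to the coefficient of the depletion of $g$ in $\sum_a\xi(\bar a)^{-1}F'_a$. Then $\beta(F)\ne0$, so $\vartheta(\beta)\ne0$ by Theorem~\ref{thm:inj}. By \eqref{eq:hecke}, $\vartheta(\beta)$ has Galois representation $r$.
\end{proof}

\subsection{The inner product formula (I)}
Let $\II$ be a Steinberg branch. Make it a $\Lambda_0$-algebra by $[a]\mapsto\kappa(a)/a$. Put $\rho=T_\II\otimes\kappa^{-1}$, so that $\det\rho=\omega$. Let $\beta_\II:\bS_0\otimes\II\to\II$ be a nonzero Hecke-equivariant map, and put
\[
\varphi=\vartheta(\beta_\II\circ\Nm)\in\cA\otimes\II .
\]
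By \eqref{eq:hecke}, $\varphi$ is an eigenform with $r=\rho|_{G_K}\oplus1$. Comparing Hodge--Tate weights at classical points shows that its character $\Psi$ is $\Fil^-\rho$. Define
\[
\theta=\sum_{\substack{x\in\cO_K/\mu_K\\(x,Mp)=1}}[\rN x]q^{\rN x},\qquad
E=\sum_{d\mid M}\frac{\mu(d)}{d^2}\sum_{p\nmid n}\sigma_1(n)q^{M^2n/d},\qquad
\LRS=\beta_\II(e(\theta E)).
\]

\begin{proposition}\label{prop:inner}
For every $\beta'\in\bS^*$ we have $\langle\varphi,\vartheta'(\beta')\rangle\in|Z|\,\LRS\,\II$.
\end{proposition}
\begin{proof}
\underline{Step 1.} Define $F\in\bS\otimes\II$ by $\beta'(F)=\langle\varphi,\vartheta'(\beta')\rangle$. Write $a_n$ for the image of $T_n$ in $\II$. By \eqref{eq:hecke},
\[
F_{\lambda a}|T_\ell=a_\ell F_a=F_{\bar\lambda a}|T_\ell
\]
for every split prime $\ell\notin S$. On a Steinberg branch $a_\ell\ne0$ for a set of primes of density one, so $F$ is $Z$-invariant. The eigenvalues at split primes determine an eigenform up to twist by $\omega$, and that twist is not ordinary. Hence $F_a=a_1(F_1)\sum_{n\equiv\rN a}a_nq^n$. It remains to prove that $a_1(F_1)=|Z|M^2\LRS$.

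\underline{Step 2.} The first coefficient of $e\Theta$ is the limit of the coefficients of $q^{p^j}$ in $\Theta$, as $j$ runs through the factorials. Insert this in \eqref{eq:pairing}. The rational vectors of norm $p^j$ form the orbit of $v=\pi^je_0$, with stabilizer $U(B)(\QQ)$, so we can unfold. By Lemma~\ref{lem:local}(1), the sum away from $p$ is over
\[
h\in U(B)(\QQ)\backslash U(B)(\Af^p)/(J\cap U(B)).
\]
The sum at $p$ is over the cosets $gI_p$ such that $g^{-1}v$ lies in a fixed $I_p$-stable thickening of $\cX_-$. The term for $gI_p$ is the integral of $\chi((u,v))$ against $\varphi_h$ over $g\cX_+$.

For large $j$ these sets $g\cX_+$ partition $\{u\in\cX:(u,v)\in\cO_{K_p}^\times\}$. To see this, move $u$ to $f_+$. The cosets with $f_+\in g\cX_+$ form $\cN^+/\cN_0^+$. Exactly one of them qualifies, because $\cN^+$ acts simply transitively on the vectors with a given norm and a given nonzero product with $f_+$.

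Scaling by $\pi^j$ multiplies $\varphi$ by $a_p^j$, which tends to $1$. We conclude that
\[
a_1(F_1)=\sum_h\varphi_h(\Phi_0),\qquad\Phi_0(x,b)=[\rN x]\,\one[x\in\cO_{K_p}^\times,\ b\in\cO_{B,p}^\times].
\]

\underline{Step 3.} Each $\Theta_a(\Phi_0,h)$ is the product of a theta series of $K$ and a theta series of $B$. The former sum over $a$ to $\theta$. The determinant divides the set of $h$ into $|Z|$ double coset spaces for $B^1$, with representatives $\diag(a',1,\bar a'^{-1})$ for units $a'$ at $\Sigma$. We show that on each of them the theta series of $B$ sum to $M^2E$.

The group $B^1(\QQ)$ is simply transitive on the elements of norm $n$. So the coefficient of $q^n$, for $p\nmid n$, is the product over $\ell\ne p$ of the weighted numbers of $J_\ell\cap B_\ell^1$-orbits of norm $n$. For $\ell\notin S$ this number is the $\ell$-factor $\sigma_{1,\ell}(n)$ of $\sigma_1(n)$.

Let $\ell\in\Sigma$. An orbit in the support is determined by the $\ZZ_\ell$-lattice $L\subset\cO_\ell$ spanned by $Mb_+$ and $M^{-2}b_-$, together with the primitive class of $Mb_+$ in $L/ML$. The index of $L$ is the $\ell$-part of $n/M$. The weight is $\psi(\tr ab_+)$ for a unit $a$, which we absorb into $L$. With $M_\ell$ the $\ell$-part of $M$, the sum over primitive classes is
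\[
M_\ell^2\bigl(\one[\tr L\subset M\ZZ_\ell]-\ell^{-2}\,\one[\tr L\subset\ell^{-1}M\ZZ_\ell]\bigr).
\]
The sum over $L$ is $M_\ell^2\bigl(\sigma_{1,\ell}(n/M^2)-\ell^{-2}\sigma_{1,\ell}(n\ell/M^2)\bigr)$, as required.
\end{proof}

\subsection{The inner product formula (II)}
We now compare $\LRS$ with the image $\Lan(\kappa)\in\II$ of $\Lan$ under $\kappa$. Following the idea of Borisov and Gunnells \cite{BG}, we read a product of Eisenstein series as a generating series of intersection numbers.

\begin{proposition}\label{prop:geodesic}
There is an alternating bilinear form $\mathsf b:\fa T_\II\times\fa T_\II\to\II$ with $\LRS=\mathsf b(m(\kappa),\jmath m(\kappa))$. In particular, $\ord_P\LRS\ge\ord_P\Lan(\kappa)$ for every height-one prime $P\not\supset\fa$.
\end{proposition}
\begin{proof}
The correspondence $W_r\langle u\rangle^{-1}T_n$ is given by the integral matrices
\[
\begin{pmatrix}p^rA&B\\p^rC&p^rD\end{pmatrix}\quad\text{of determinant }np^r,\text{ with }M^2\mid C\text{ and }C\equiv u\pmod{p^r}.
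\]
This set is stable under minus the adjugate. So Ohta's pairing \cite{Ohta},
\[
[x,x']=\lim_r\sum_{u\in(\ZZ/p^r)^\times/\pm1}\bigl(x\cdot W_r\langle u\rangle^{-1}U_p^rx'\bigr)[u]\in\Lambda_{\rm wt},
\]
is alternating, and $\fh$ is self-adjoint for it. Put $\mathsf b(x,x')=\pm\beta_\II(\sum_n[x,T_nx']q^n)$, with the sign chosen at the end.

Conjugate these matrices by the two that carry $\{\infty,0\}$ to $\{\infty,a/p^r\}$ and to $\{\infty,b/p^r\}$. We find that $(\{\infty,a/p^r\}\cdot W_r\langle u\rangle^{-1}T_n\{\infty,b/p^r\})$ is the sum of the intersection numbers of $\{\infty,0\}$ with $\gamma\{\infty,0\}$ in the upper half plane, over the integral matrices
\[
\gamma=\begin{pmatrix}s&t\\C&v\end{pmatrix}\equiv u\begin{pmatrix}-a&-ab\\1&b\end{pmatrix}\pmod{p^r},\qquad\det\gamma=np^r,\quad M^2\mid C.
\]
The idempotent $\mathsf e$ replaces the condition $t\in\ZZ$ by the weight $\sum_{d\mid M}\mu(d)d^{-1}\one[t\in d^{-1}\ZZ]$. The condition $(n,M)=1$ says that $(sv,M)=1$. No entry of $\gamma$ is zero, so the geodesics have no common endpoint. They cross exactly when $sv>0>tC$, with sign $\mathrm{sgn}(sC)$ for a suitable orientation.

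Now integrate $\kappa(a)\,\kappa\omega(b)$, and use that $\langle u\rangle$ acts on $\II$ by $\kappa^2\omega(u)/u$. The weight of $\gamma$ becomes $\mathrm{sgn}(sC)\kappa(sv)\omega(v)C^{-1}$. There are four sign patterns, they contribute equally, and $\gamma$ is counted modulo $\pm1$. Hence
\[
\mathsf b\Bigl(\int\kappa\,d\bfm,\int\kappa\omega\,d\bfm\Bigr)=\pm2\,\beta_\II(e(\theta'E')),
\]
where
\[
\theta'=\sum_{\substack{s,v>0\\(sv,Mp)=1}}\kappa(sv)\omega(v)q^{sv},\qquad
E'=\sum_{d\mid M}\frac{\mu(d)}d\sum_{t,C}C^{-1}q^{tC}.
\]
In the last sum $t\in d^{-1}\ZZ$ and $C\in M^2\ZZ$ are positive and prime to $p$.

With $D=q\,d/dq$ we have $\theta'=D\theta$ and $DE'=E$. Since $eD=0$, it follows that $e(\theta'E')=-e(\theta E)$. Finally, the two integrals are $(1+\jmath)m(\kappa)$ and $(1-\jmath)m(\kappa)$. Their pairing is $-2\,\mathsf b(m(\kappa),\jmath m(\kappa))$, so the factors of $2$ cancel.
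\end{proof}

\section{Zeta elements, congruences and main conjectures}

\subsection{Vanishing of $\mu$-invariants}
In this subsection $\cO$, $\varpi$ and $\Lambda$ refer to the coefficients of the point $y$.

\begin{proposition}\label{prop:mu}
Let $y$ be a point of any branch.
\begin{enumerate}
\item The image $h_y$ of $h$ is a primitive vector of $T_y$.
\item For $\eta\in\{1,\omega\}$, the module $X(T_y\otimes\eta)$ is torsion with $\mu$-invariant zero.
\item The elements $\Lan_y$ and $\Lalg_y$ are nonzero, and $\mu(\Lalg_y)\le\mu(\Lan_y)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $x\in T_y$ be a primitive eigenvector of $\jmath$. By Corollary~\ref{cor:mu}, $x\wedge\bfm_y$ is nonzero modulo $\varpi$. By Theorem~\ref{thm:kato}(2), so are $h_y$ and the local class $\bz_1(x)\wedge h_y$. This proves (1), and it shows that $\Lan_y\ne0$.

(2) Put $\bT=T_y\otimes\eta\otimes\Lambda^\iota$ and $\Omega=\Frac(\Lambda/\varpi)$. Let $D=\bT\otimes\Omega$ and $D'=D^*(1)$. For the appropriate sign of $x$, Theorem~\ref{thm:kato}(1) shows that the classes $\bz_n(x)$ descend to classes for $\bT$ over the real subfields of the $\QQ(\mu_n)$. The bottom class $z$ generates $H^1(\QQ_p,\Fil^-\bT)$ after localization at $(\varpi)$.

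Suppose (2) fails. By Poitou--Tate duality, the group of everywhere locally trivial classes in $H^1(G_{\QQ,S},\bA)$ then has infinite $\varpi$-torsion. So there is a nonzero class $z^*\in H^1(G_{\QQ,S},D')$ which annihilates the image of $H^1(\QQ_v,\bT)$ for every $v\in S$, including $\infty$. We use $z$ and $z^*$ also for cocycles with values in $D$ and $D'$. Their cup product is everywhere locally trivial, hence trivial. Write $z\cup z^*=db$ for a cochain $b$ with values in $\Omega(1)$.

Let $G'\subset G_{\QQ,S}$ be the open subgroup which acts trivially on $\bar\rho$, on $\mu_{2p}$, and on the $p$-th roots of the primes in $S$. It acts on $D$ by a scalar character $t$. Take a prime $\ell$ allowed in the Euler system, with $\Frob_\ell\in G'$. Let $\chi_\ell$ be a nonzero $\mathbb F_p$-valued character of conductor $\ell$. It is trivial at every place in $S$. The Euler factor at $\ell$ is invertible in $\Omega$, so the class of level $\ell$ provides a cochain $z'$ with $dz'=\chi_\ell\cup z$. For $v\in S$, the restriction of $z'$ is a cocycle whose class lies in the span of the image of $H^1(\QQ_v,\bT)$.

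The $2$-cocycle $z'\cup z^*+\chi_\ell\cup b$ therefore has invariant zero at every $v\in S$. By reciprocity its invariant at $\ell$ is zero too. We have $H^1(\QQ_\ell,D)=0$, so locally $z=dz_0$, and the cocycle is cohomologous to $\chi_\ell\cup(b-z_0\cup z^*)$. The second factor is an unramified homomorphism and $\chi_\ell$ is ramified. So the second factor vanishes. By Chebotarev's theorem,
\[
(t(g)-1)\,b(g)=\langle z(g),z^*(g)\rangle\qquad\text{for all }g\in G'.
\]

Fix $g_0\in G'$ with $t(g_0)\ne1$. We may assume that the cocycles were chosen with $z(g_0)=z^*(g_0)=0$. Then $b(g_0)=0$, and replacing $g$ by $g_0g$ changes neither $b(g)$ nor the right-hand side. Hence $b=0$ on $G'$. It follows that $\langle z(g),z^*(g')\rangle=0$ for all $g,g'\in\ker t$. But $g_0$ is central modulo $\ker t$, so $z$ and $z^*$ are nonzero on $\ker t$. Their values there span $D$ and $D'$, by irreducibility. This is a contradiction.

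(3) In a suitable basis $\jmath=\left(\begin{smallmatrix}1&\varpi^s\\0&-1\end{smallmatrix}\right)$ with $\varpi^s\mid2$. Then $\jmath\equiv1\pmod{\varpi^s}$, so $\mu(\Lan_y)\ge s$. Also $H^1(\mathbb R,\bT)\simeq\Lambda/\varpi^s$ for both $\eta$.

Up to finitely generated $\cO$-modules, $H^2(C(T_y\otimes\Lambda^\iota))$ is dual to the Selmer group $\mathcal S$ over $K$. Let $c$ be complex conjugation. Corestrictions from $K$ are trivial at $\infty$, so $(1+c)\mathcal S$ is cofinitely generated over $\cO$ by (2). The classes killed by $1+c$ descend to $\QQ$ after twisting by $\omega$. They satisfy the local conditions at finite places up to cofinitely generated $\cO$-modules. By (2) they form a cotorsion module whose $\mu$-invariant is at most $s$, the contribution of the real place. So $H^2$ is torsion with $\mu$-invariant at most $s$. The other cohomology groups vanish by irreducibility and the Euler characteristic formula.
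\end{proof}

\subsection{The Euler system divisibility}
Over $\Lambda[1/p]$, the element $\Lan_y$ is the product of the two measures $x\wedge m_y$, for eigenvectors $x$ of $\jmath$ of either sign. By duality,
\begin{equation}\label{eq:factor}
(\Lalg_y)=\prod_{\eta}\Bigl(\chari X(T_y\otimes\eta)\cdot\chari H^2(\QQ_p,\Fil^+\bT)\prod_{\ell\in\Sigma}\chari H^2(\QQ_\ell,\bT)\Bigr)
\end{equation}
in $\Lambda[1/p]$. The factors at $\ell\in\Sigma$ are the usual Euler factors.

\begin{proposition}\label{prop:upper}
On a Steinberg branch, $\delta\in\II[[\Gamma]]$.
\end{proposition}
\begin{proof}
We use two Euler system bounds. At a weight two point with nontrivial character, Kato's divisibility \cite[Theorem 12.5(3) and \S17.13]{Kato} says that $\delta_y\in\Lambda[1/p]$.

At all but finitely many points $y$, the group $G_{\QQ(\mu_{p^\infty})}$ contains an element acting on $T_y$ as a nontrivial unipotent. Rubin's theorem \cite[Theorems II.3.4 and II.3.8]{Rubin} then says that $\chari X(T_y\otimes\eta)$ divides, in $\Lambda[1/p]$, the index of the bottom Euler system class in $H^1(\QQ_p,\Fil^-\bT)$. Each local term in \eqref{eq:factor} divides a characteristic polynomial of a fixed element of the decomposition group with nontrivial image in $\Gamma$. By Theorem~\ref{thm:kato} there is therefore an element $\Xi'\in\II[[\Gamma]]$, nonzero modulo the maximal ideal of $\II$, with $y(\Xi')\delta_y\in\Lambda[1/p]$ at these points.

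Suppose that $\delta$ has a pole along a height-one prime $\mathfrak P\not\ni p$. Since $\Lalg_y\ne0$ for every $y$, we have $\mathfrak P\cap\II=0$. At every $\overline\QQ_p$-point of $V(\mathfrak P)$ outside a proper closed subset, the corresponding $\delta_y$ has a pole. If $\Xi'\notin\mathfrak P$, this contradicts Rubin's bound. If $\Xi'\in\mathfrak P$, then $V(\mathfrak P)$ is finite over $\II$. Its points of weight two are then dense, and this contradicts Kato's bound.

Thus $\delta\in\II[[\Gamma]][1/p]$. By Proposition~\ref{prop:mu}(3), its coefficients take integral values at every point. They lie in $\II$ because $\II$ is normal.
\end{proof}

\subsection{The congruence divisibility}
Let $\II$ be a Steinberg branch and $P$ a height-one prime of $\II$, possibly containing $p$. Let $R$ be the completion of $\II_P$ and $F_R$ its fraction field. Scale $\fa$ and $\beta_\II$ so that both are nonzero modulo $P$. By Theorem~\ref{thm:inj}, $\varphi$ is nonzero modulo $P$.

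\begin{lemma}\label{lem:scalar}
Modulo $P$, the representation $\rho$ is nonscalar on $G_{K_p}$ and absolutely irreducible on $G_K$.
\end{lemma}
\begin{proof}
The ratio of the two characters of $G_{K_p}$ is $\kappa^2$ on inertia. If $\rho$ is scalar there, then $\kappa^2=1$ modulo $P$. So $P$ has residue characteristic zero, and it defines an ordinary, hence overconvergent, eigenform of weight one. Its Galois representation is unramified over $K_p$. By \cite[Theorem 1.0.3]{Pan}, an overconvergent eigenform of weight one whose representation is Hodge--Tate of weights $(0,0)$ has classical eigenvalues. The representation would thus have finite image. But at the Steinberg prime $\ell_0$ its Frobenius eigenvalues have ratio $\ell_0$. This proves the first assertion.

If $\rho|_{G_K}$ were reducible modulo $P$, it would be a sum of two conjugate characters. These agree on $G_{K_p}$, because $\Fil^-\rho$ extends to $G_{\QQ_p}$. This contradicts the first assertion.
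\end{proof}

The next proof is the lattice construction in the form given by Bella\"iche and Chenevier \cite{BC}. We adjoin a local trivialization to the coefficient module, as Dasgupta and Kakde do in \cite{DK}. This avoids any distinguishedness hypothesis.

\begin{proposition}\label{prop:lower}
We have $\LRS\ne0$ and $\mathrm{length}_R\,H^1(C(\rho\otimes F_R/R))\ge\ord_P\LRS$, where $C$ is formed with the quotient map to $\Fil^-\rho$.
\end{proposition}
\begin{proof}
Let $\TT_R$ be the local factor of $\TT\otimes R$ acting on $\varphi$. It is reduced, and $\varphi$ defines a homomorphism $\TT_R\to R$. By Lemma~\ref{lem:scalar}, the residual representation $\rho\oplus1$ has two distinct absolutely irreducible constituents. By \cite[Theorem 2.22]{Che} and \cite[\S1.4]{BC}, we can write
\[
r=\begin{pmatrix}\mathsf a&\mathsf b\\\mathsf c&\mathsf d\end{pmatrix},\qquad
r(\TT_R[G_K])=\begin{pmatrix}M_2(\TT_R)&\cB^2\\\cC^2&\TT_R\end{pmatrix}.
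\]
Here $\cB$ and $\cC$ are finitely generated submodules of the total fraction ring. Let $\TT^{\rm st}$ be the quotient of $\TT_R$ given by the components on which $r$ is irreducible. Then $\cB$ and $\cC$ are faithful $\TT^{\rm st}$-modules. Let $\fc\subset R$ be the image of $\ker(\TT_R\to\TT^{\rm st})$. It is nonzero because the representation of $\varphi$ is reducible.

\underline{Step 1: $\fc\subset\LRS R$.} On a reducible component, $\mathsf d$ is a conjugate self-dual character. At $p$ it is one of $\Psi^{-1},1,\Psi$, and only $1$ is conjugate self-dual. So $\mathsf d$ has finite order, which is a power of $p$ because $\mathsf d$ is residually trivial. Being trivial at $p$, it restricts to $1$ and not to $\omega$ on the id\`eles of $\QQ$. It therefore factors through a fixed quotient of $G_K$, which class field theory and the map $a\mapsto a/\bar a$ identify with $Z$.

Let $\mathsf n\in\TT_R$ be the sum of $\mathsf d(g)$ over representatives of this quotient. It acts on $\varphi$ by $|Z|$, and it vanishes on the reducible components with $\mathsf d\ne1$. Since \eqref{eq:pairing} is perfect, there is $\varphi'$ in the corresponding local factor of $\cA'\otimes R$ with $\langle\varphi,\varphi'\rangle=1$. Let $t\in\ker(\TT_R\to\TT^{\rm st})$, with image $t_0\in\fc$. Then $\mathsf nt\varphi'\in\cA'^1\otimes R$. By Propositions~\ref{prop:endo} and~\ref{prop:inner},
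\[
|Z|\,t_0=\langle\varphi,\mathsf nt\varphi'\rangle\in|Z|\,\LRS R .
\]
This proves the claim, and it shows that $\LRS\ne0$.

\underline{Step 2: the local condition.} We may assume $\fc\ne R$. Let $I$ be the kernel of $\TT^{\rm st}\to R/\fc$. Then $\cB\cC\subset I$, and modulo $I$ we have $\mathsf a\equiv\rho$ and $\mathsf d\equiv1$. Index the first two coordinates by $+$ and $-$, according to the filtration of $\rho$. For $g\in G_{K_p}$, both $\mathsf a_{-+}$ and $\mathsf a_{--}-\Psi$ lie in $I$.

On each component of $\TT^{\rm st}$ choose a nonzero row vector $(x,x',y)$ on which $G_{K_p}$ acts by $\Psi$. Thus, for $g\in G_{K_p}$,
\begin{align*}
x(\mathsf a_{++}-\Psi)+x'\mathsf a_{-+}+y\,\mathsf c_+&=0,\\
x\,\mathsf a_{+-}+x'(\mathsf a_{--}-\Psi)+y\,\mathsf c_-&=0,\\
x\,\mathsf b_++x'\mathsf b_-+y(\mathsf d-\Psi)&=0 .
\end{align*}
By Lemma~\ref{lem:scalar}, one of $\mathsf a_{++}-\Psi$ and $\mathsf a_{+-}$ is a unit for some $g$. So $x\in x'I+y\,\cC$. In particular $(x',y)\ne0$ on each component. Adding $c_0$ times the third basis vector to the second, for $c_0\in\cC$, preserves all the properties above and replaces $x'$ by $x'+yc_0$. For a general $c_0$ this is nonzero on each component. We may therefore assume that $x'=1$.

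Put $\cB'=\cB+\TT^{\rm st}y$. Then $x\mathsf b_+\in I\cB+y\,\cC\cB\subset I\cB'$. The third equation gives $\mathsf b_-\equiv(\Psi-1)y\pmod{I\cB'}$. So $(\mathsf b,y)$ is a $1$-cocycle of $C(\rho\otimes\cB'/I\cB')$.

\underline{Step 3: the bound.} The cocycle defines a map
\[
\Hom_R(\cB'/I\cB',F_R/R)\longrightarrow H^1(C(\rho\otimes F_R/R)).
\]
Suppose $\xi$ is in its kernel. Then $\xi(\mathsf b(g))=(\rho(g)-1)v$ for some $v$, and $\xi(y)$ is the image of $v$ in $\Fil^-$. We have $\fc v=0$, since there are no global invariants. Evaluate at an element of $\TT_R[G_K]$ mapping to $\diag(0,0,1)$. This gives $v=0$, and so $\xi=0$. The map is thus injective.

As $\cB'$ is faithful, its Fitting ideal over $\TT^{\rm st}$ is zero. Hence the Fitting ideal of $\cB'/I\cB'$ over $R$ lies in $\fc$. Step 1 completes the proof.
\end{proof}

\begin{theorem}\label{thm:st}
On a Steinberg branch, $\delta$ is a unit of $\II[[\Gamma]]$.
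\end{theorem}
\begin{proof}
By Propositions~\ref{prop:geodesic} and~\ref{prop:lower}, $\Lan(\kappa)\ne0$. By Proposition~\ref{prop:upper}, $\Lalg(\kappa)\ne0$ as well. Fix $P$ as above. By Lemma~\ref{lem:scalar} and duality, $C(\rho\otimes R)$ has cohomology only in degree two, where it equals $H^1(C(\rho\otimes F_R/R))$. The map $x\mapsto x\wedge h$ is a multiple of the quotient map to $\Fil^-\rho$, so the length of this group is at most $\ord_P\Lalg(\kappa)$. Therefore
\[
\ord_P\Lalg(\kappa)\ge\ord_P\LRS\ge\ord_P\Lan(\kappa)=\ord_P\delta(\kappa)+\ord_P\Lalg(\kappa).
\]
So $\delta(\kappa)\in\II$ lies in no height-one prime and is a unit. Since $\II[[\Gamma]]$ is local, $\delta$ is a unit.
\end{proof}

\section{Applications to Iwasawa main conjectures}

\subsection{Level raising}
We compare two branches at a point where they meet. The first lemma follows an argument of Agashe, Ribet and Stein \cite{ARS}.

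\begin{lemma}\label{lem:sat}
We have $\End_\fh(\cJ)=\fh$.
\end{lemma}
\begin{proof}
Since $\cJ$ has generic rank one, we must show that $\fh$ is saturated in $\End_{\Lambda_{\rm wt}}(\cH)$. By freeness and control, it suffices to prove this in weight two and level $\Gamma_0(M^2p)$. A rational Hecke operator preserving the homology lies in $\End(J_0(M^2p))\otimes\cO$, so it preserves the N\'eron differentials. These are the forms $F$ such that both $F$ and $w_pF$ have integral $q$-expansion. By duality between forms and Hecke operators, it remains to show that $w_pF$ is integral for every integral ordinary $F$.

Write $F=U_pF'$ with $F'$ integral and ordinary. The form $U_pF'+w_pF'$ has level prime to $p$, so
\[
w_pF=p\,(U_pF'+w_pF')(pz)-F'.
\]
If the largest denominator of $w_p$ on the ordinary lattice were nontrivial, this identity would make it strictly smaller.
\end{proof}

\begin{lemma}\label{lem:cross}
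Let $y$ and $y'$ be points of two branches which induce the same homomorphism on $\fh$. Assume that the two characters of $G_{\QQ_p}$ in $T_y$ are distinct. Then $\delta_y/\delta_{y'}$ is a unit of $\Lambda[1/p]$.
\end{lemma}
\begin{proof}
The filtered Galois representations are isomorphic, so the algebraic sides agree. Localize $\fh$ at the common point. There $T_\fh$ has a free quotient $\Fil^-T_\fh$, and the unramified quotient of $\cH$ is $\Fil^-T_\fh\otimes\cJ$. Each coefficient of $\Col\circ\bz_1$ is a linear map $T_\fh\otimes\cJ\to\Fil^-T_\fh\otimes\cJ$. By Lemma~\ref{lem:sat} it comes from a map $T_\fh\to\Fil^-T_\fh$. So its specializations at $y$ and $y'$ agree. By Theorem~\ref{thm:kato}(2), $\bfm_y$ and $\bfm_{y'}$ are proportional.
\end{proof}

Let $\II$ be a branch through $f$, and let $y_f$ be the corresponding point.

\begin{lemma}\label{lem:raise}
Every neighbourhood of $y_f$ contains a point of $\II$ which, after one prime is added to $\Sigma$, also lies on a Steinberg branch.
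\end{lemma}
\begin{proof}
For $g\in G_\QQ$ acting on $T_\II$, put $F_g=\epsilon(g)\tr(g)^2-(1+\epsilon(g))^2\det(g)\in\II$. It vanishes where the eigenvalues of $g$ have ratio $\epsilon(g)^{\pm1}$. We first find $g$ with $F_g\ne0$ and $y_f(F_g)=0$.

Suppose the branch has complex multiplication. Take the product of inertia elements at the two primes above $p$ with cyclotomic characters $u^k$ and $u^{k-2}$, where $1\ne u\in\Gamma$. In weight $k'$ the ratio of eigenvalues is $u^{2k'-2}$, while $\epsilon(g)=u^{2k-2}$. So this $g$ works.

Otherwise choose a classical member $f'$ of weight $k'\ne k$. Consider the Lie algebra of the image of $\mathrm{ad}^0\rho_f\oplus\mathrm{ad}^0\rho_{f'}\oplus\epsilon$. If its projection to the first and third factors were injective, Goursat's lemma would make $\mathrm{ad}^0\rho_{f'}$ isomorphic, on an open subgroup, to a conjugate of $\mathrm{ad}^0\rho_f$ under $G_{\QQ_p}$ acting on coefficients. The Hodge--Tate weights rule this out. The kernel is thus a nonzero semisimple ideal, and the exponential of a small non-nilpotent element of it gives $g$.

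By Chebotarev's theorem and Weierstrass preparation, there is a prime $\ell_0\notin S$ such that $F_{\Frob_{\ell_0}}$ has a zero $y$ in the given neighbourhood. Now use Ribet's argument \cite{Ribet}. Let $\cH'$ be the analogue of $\cH$ with additional level $\Gamma_0(\ell_0)$. By Ihara's lemma, the degeneracy map $\cH'\to\cH^2$ is surjective, and the transfer $\cH^2\to\cH'$ is split injective over $\Lambda_{\rm wt}$. Their composite has determinant a unit times $F_{\Frob_{\ell_0}}$. If no $\ell_0$-new component passed through $y$, both maps would be isomorphisms at $y$, which is impossible. An $\ell_0$-new component gives a Steinberg branch.
\end{proof}

\subsection{The cyclotomic main conjecture}

\begin{proof}[Proof of Theorem \ref{main:A}]
Parts (1) and (3) are Proposition~\ref{prop:mu}(2) and Corollary~\ref{cor:mu}.

Take $y$ as in Lemma~\ref{lem:raise}, close enough to $y_f$ that its two local characters are distinct. Adding $\ell_0$ to $\Sigma$ multiplies $\Lan_y$ and $\Lalg_y$ by the same Euler factors, up to units of $\Lambda[1/p]$. So Theorem~\ref{thm:st} and Lemma~\ref{lem:cross} show that $\Lan_y$ and $\Lalg_y$ have the same $\lambda$-invariant. Both $\lambda$-invariants are constant near $y_f$, since the two power series are nonzero at $y_f$. Hence they are equal at $y_f$.

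The integrals $\int_x^{x'}f_\alpha(z)\,dz$ of the depleted form are invariant modulo $p^r$ under the group defining $X_r$. They define Hecke-equivariant linear forms on $\cH$, one for each sign. Up to a constant, $\Lan_{y_f}$ is therefore the product of the two functions $\cL_p(f/\QQ)^\eta$ with the Euler factors at $\Sigma$ that occur in \eqref{eq:factor}. The term at $p$ in \eqref{eq:factor} is trivial, because $\alpha$ is not a root of unity. Thus
\[
\sum_\eta\lambda\bigl(\cL_p(f/\QQ)^\eta\bigr)=\sum_\eta\lambda\bigl(X_{\ord}(f/\QQ_\infty)^\eta\bigr).
\]
By \cite[Theorem 17.4(2)]{Kato}, which allows $p=2$, the characteristic ideal of $X_{\ord}(f/\QQ_\infty)^\eta$ divides $\cL_p(f/\QQ)^\eta$ in $\Lambda[1/p]$ for each $\eta$. Both divisibilities must then be equalities. Part (3) makes them equalities in $\Lambda$.
\end{proof}

\begin{corollary}\label{cor:E}
Let $E/\QQ$ be an elliptic curve with good ordinary reduction at $p\in\{2,3\}$, and suppose that $E[p]$ is absolutely irreducible. Then the dual of $\mathrm{Sel}_{p^\infty}(E/\QQ_\infty)$ is finitely generated over $\ZZ_p$. Its characteristic ideal is generated by the Mazur--Swinnerton-Dyer $p$-adic $L$-function, normalized by the N\'eron period $\int_{E(\mathbb R)}|\omega_E|$.
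\end{corollary}
\begin{proof}
The dual Selmer group is $X_{\ord}(f/\QQ_\infty)^1$ for the newform $f$ of $E$. The N\'eron period generates the image of the period lattice under $z\mapsto z+\bar z$, whether $E(\mathbb R)$ has one or two components. The curve is isogenous to the optimal curve by an isogeny of degree prime to $p$, and the Manin constant is prime to $p$ by \cite{AU}. So the N\'eron period is a $p$-adic unit times $\Omega_f^+$, and Theorem~\ref{main:A} applies.
\end{proof}

\end{document}
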